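\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\p}[1]{\mathbb{P}^{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Non-integrable distributions of general type]{Boundedness of bracket-generating distributions of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
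We prove effective birationality, birational boundedness and a Hurwitz bound for minimal bracket-generating distributions of general type, in every dimension and rank. The first two statements are false for foliations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $n$. A \emph{distribution} $\sD$ on $X$ is given by an exact sequence
\[
\sD ~:~ 0\longrightarrow T_\sD\longrightarrow T_X\longrightarrow N_\sD\longrightarrow 0,
\]
where $T_\sD\neq0$ and $N_\sD$ is torsion free. Its \emph{canonical divisor} $K_\sD$ is defined by $\cO_X(-K_\sD)=\det T_\sD$. One says that $\sD$ is a \emph{foliation} if $[T_\sD,T_\sD]\subset T_\sD$, and that $\sD$ is \emph{bracket-generating} if the local sections of $T_\sD$ and their iterated Lie brackets span $T_X$ at the generic point. In codimension one, exactly one of these two things happens.

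A codimension one distribution of degree $d$ on $\p3$ has canonical bundle $\cO_{\p3}(d-2)$. Once $d$ is fixed there is a finite dimensional family to be sorted out. This was done by Calvo-Andrade, Corr\^ea and Jardim \cite{CCJ} for $d\le1$, where $K_\sD$ is negative, and by Galeano, Jardim and Muniz \cite{GJM} for $d=2$, where $K_\sD$ is trivial. In all the remaining cases $K_\sD$ is big, and the degree is recovered from the volume $K_\sD^3=(d-2)^3$. The volume makes sense on any variety. A basic question for a general classification is therefore whether bounding the volume still leaves finitely many families when $X$ is allowed to vary.

When $T_\sD=T_X$ the answer is positive. By the theorem of Hacon--McKernan, Takayama and Tsuji \cite{HM,Ta,Ts}, extended to singular varieties in \cite{HMX2}, a fixed multiple of the canonical divisor defines a birational map on every $n$-fold of general type. Hacon, McKernan and Xu also bounded the number of automorphisms linearly in the volume \cite{HMX1}.

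For foliations the answer is negative, already on surfaces. L\"u showed that no fixed multiple of $K_\sD$ is birational for all foliations of general type \cite{Lu}, and foliations of fixed volume need not be birationally bounded, see Example \ref{ex:xiao}. To recover finiteness, Hacon and Langer \cite{HL} fix the whole Hilbert function, while Spicer and Svaldi \cite{SS} replace $K_\sD$ by $K_\sD+\epsilon K_X$; see also \cite{CZ}. The existence of a lower bound for the volume of a foliated surface is recorded as open in \cite{Xu}.

We show that these pathologies disappear for bracket-generating distributions. Say that $\sD$ is \emph{minimal of general type} if $X$ is klt, $K_\sD$ is $\Q$-Cartier, nef and big, and $\sD$ has log canonical singularities in the sense recalled in Section \ref{subsect:sing}. A general distribution of codimension one and degree $d\ge3$ on $\p3$ is of this kind.

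\begin{mthm}
For each $n$ there are positive integers $m_n$ and $c_n$ such that the following hold for bracket-generating distributions $\sD$, minimal of general type, on projective varieties $X$ of dimension $n$.
\begin{enumerate}
\item The linear system $|mK_\sD|$ defines a birational map for every $m\ge m_n$. In particular, $K_\sD^n\ge m_n^{-n}$.
\item For each $v>0$, the pairs $(X,\sD)$ with $K_\sD^n\le v$ are birationally bounded.
\item Every finite group of automorphisms of $X$ preserving $\sD$ has order at most $c_nK_\sD^n$.
\end{enumerate}
In particular, these statements hold for all non-integrable codimension one distributions that are minimal of general type.
\end{mthm}

Item (2) bounds the distribution together with the variety. It means that there are finitely many algebraic families of projective varieties with distributions such that each $(X,\sD)$ is birationally equivalent to a member of one of them. We assume no bound on the Cartier indices or on the log discrepancies of $X$. Table \ref{table} compares the three situations discussed above.

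\begin{table}[ht]\centering
\begin{tabular}{|l|c|c|c|}\hline
 & Varieties & Foliated surfaces & Bracket-generating\\ \hline\hline
Effective birationality & true & false & true\\ \hline
Lower bound on the volume & true & asked, see \cite{Xu} & true\\ \hline
Birational boundedness & true & false & true\\ \hline
Hurwitz bound & true & asked, see \cite{SS} & true\\ \hline
\end{tabular}
\medskip
\caption{Finiteness statements in terms of the canonical volume alone. The last column is the Main Theorem.}
\label{table}
\end{table}

The proof compares $K_\sD$ with $K_X$ in both directions: we show that $CK_\sD+K_X$ and $CK_\sD-K_X$ are pseudoeffective for a constant $C$ depending only on $n$.

The comparison with the minus sign is where the brackets enter, see Section \ref{subsect:brackets}. Miyaoka \cite{Mi} used the linearity of the Lie bracket to deduce integrability from slope inequalities. We run this argument backwards along the derived flag of $\sD$, using the semipositivity theorem of Campana and P\u aun \cite{CP}.

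The comparison with the plus sign is needed first, and it occupies Section \ref{sect:small}. Birkar's theorems on Fano varieties \cite{B1,B2} reduce it to a bounded family. There we pass to a limit of coefficients, in the spirit of \cite{HMX1,HMX2}.

Finally, in Section \ref{sect:nef} we construct a model with controlled singularities on which Birkar's birationality theorem \cite{B3} applies to $K_X+tK_\sD$. The idea of passing through such adjoint divisors is taken from \cite{SS}, where the corresponding statements are proved for foliated surfaces; \cite{B3} is applied to that case in \cite{CZ}. Items (2) and (3) are then deduced in Sections \ref{sect:volume} and \ref{sect:aut}, following the pattern of \cite{HMX1}.

We do not construct minimal models, and we do not describe the set of volumes. This leaves two questions about bracket-generating distributions with log canonical singularities.
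\begin{enumerate}
\item Can the nefness of $K_\sD$ be dropped from the Main Theorem?
\item Do the volumes satisfy the descending chain condition?
\end{enumerate}

\section{Preliminaries and notation}\label{sect:pre}

We follow \cite{KM} for the terminology of the minimal model program (MMP). A \emph{model} of $X$ is a normal projective variety with the same function field, and a \emph{divisor over} $X$ is a prime divisor $E$ on some model. We write $\ord_E(M)$ for the coefficient of $E$ in the pullback of a $\Q$-Cartier divisor $M$. The log discrepancy of $E$ with respect to a pair $(X,B)$ is $A_{X,B}(E)$, and $A_X:=A_{X,0}$. A pair is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$.

\subsection{Singularities of distributions}\label{subsect:sing}

A distribution $\sD$ of rank $r$ is determined by its generic fibre, a subspace of $\Der_\C\C(X)$. Hence it induces a distribution on every model $Y$. We fix a generator of the top exterior power of this subspace. This singles out canonical divisors $K_{\sD,Y}$ that are compatible with pushforward.

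Set $\eps(E)=0$ if $\sD$ is tangent to $E$ at its generic point, and $\eps(E)=1$ otherwise. If $Y$ is smooth and $\Sigma$ is a reduced simple normal crossing divisor, then
\begin{equation}\label{eq:log}
\det\bigl(T_\sD\cap T_Y(-\log\Sigma)\bigr)=\cO_Y(-L_\Sigma),\qquad
L_\Sigma:=K_{\sD,Y}+\sum_{E\subset\Sigma}\eps(E)E .
\end{equation}
When $K_\sD$ is $\Q$-Cartier and $E$ lies on a resolution $Y\to X$, put
\[
A_\sD(E):=\ord_E(K_{\sD,Y})-\ord_E(K_\sD)+\eps(E).
\]
As for foliations, $\sD$ is \emph{log canonical} if $A_\sD(E)\ge0$ for every $E$ over $X$. Canonical singularities, defined by $A_\sD\ge\eps$, are a special case. If $\Delta$ is an effective $\Q$-divisor with $K_\sD+\Delta$ $\Q$-Cartier, we define $A_{\sD,\Delta}$ and log canonical pairs $(\sD,\Delta)$ by subtracting $\ord_E(K_\sD+\Delta)$ instead.

Let $f$ be a finite morphism sending a prime divisor $\widetilde E$ onto $E$. At the generic point of $\widetilde E$, the logarithmic tangent sheaf is the pullback of the one at $E$. Moreover, $\eps(E)=1$ exactly when the fibre of $T_\sD\cap T_Y(-\log E)$ contains the Euler field of $E$. So the induced distribution $\widetilde\sD$ has $\eps(\widetilde E)=\eps(E)$, and near that point
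\begin{equation}\label{eq:cover}
K_{\widetilde Y}+\widetilde E=f^*(K_Y+E),\qquad
K_{\widetilde\sD}+\eps(E)\widetilde E=f^*\bigl(K_{\sD,Y}+\eps(E)E\bigr).
\end{equation}

\begin{lemma}\label{lem:discrepancy}
If $X$ is klt and $K_\sD$ is $\Q$-Cartier, then $A_\sD(E)\le A_X(E)$ for every divisor $E$ over $X$.
\end{lemma}

\begin{proof}
The statement is local on $X$. The index one cover of $K_\sD-K_X$ is \'etale in codimension one, hence klt, and by \eqref{eq:cover} it multiplies both sides by the same ramification index. So we may assume that $\det N_\sD^*=\cO_X(K_X-K_\sD)$ is generated by a reflexive $(n-r)$-form $\omega$.

Let $Y$ be a resolution on which $E$ is a smooth divisor. By \eqref{eq:log}, the annihilator of $\sD$ in $\Omega^1_Y(\log E)$ has determinant $\cO_Y(K_Y+E-L_E)$. Therefore $\omega$ vanishes along $E$, as a logarithmic form, to order $A_X(E)-A_\sD(E)$. This order is nonnegative, because reflexive forms on a klt variety are regular on any resolution \cite[Theorem 1.4]{GKKP}.
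\end{proof}

\begin{example}\label{ex:general}
Let $X$ be a smooth threefold and let $\sD$ be non-integrable, given by $\omega\in H^0(\Omega^1_X\otimes N)$. Let $M$ be the zero divisor of $\omega\wedge d\omega$. The logarithmic order of this $3$-form along $E$ is $A_X(E)+\ord_E(M)$, and it is at least twice that of $\omega$. Hence $2A_\sD\ge A_{X,M}$, and $\sD$ is log canonical whenever $(X,M)$ is.

Suppose that the sections of $\Omega^1_X\otimes N$ generate $1$-jets. At each point, $\omega\wedge d\omega$ is a nondegenerate quadratic form in the six coefficients of $\omega$ and $d\omega$. For a general $\omega$ these have no common zero, so $M$ is smooth by generic smoothness. In particular, a general codimension one distribution of degree $d\ge3$ on $\p3$ is minimal of general type.
\end{example}

\subsection{Results from birational geometry}\label{subsect:facts}

The following hold over any algebraically closed field of characteristic zero. All varieties are projective of dimension $d$.
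\begin{enumerate}
\item[(F1)] A klt pair has finitely many exceptional divisors of log discrepancy less than $1$. Any set of them, possibly empty, is the set of exceptional divisors of a birational morphism from a $\Q$-factorial variety. A $\Q$-factorial klt pair with big boundary has an MMP ending in a minimal model or a Mori fibre space \cite{BCHM}.
\item[(F2)] There is $m=m(d)$ such that every klt Fano variety $X$ carries a boundary $B$ with $(X,B)$ log canonical and $m(K_X+B)\sim0$ \cite[Theorem 1.1]{B1}.
\item[(F3)] For $\epsilon>0$, the $\epsilon$-lc Fano varieties are bounded \cite[Theorem 1.1]{B2}.
\item[(F4)] There is $m=m(d,\epsilon)$ such that $|mJ|$ is birational whenever $X$ is $\epsilon$-lc, $J$ is a nef and big integral Weil divisor, and $J-K_X$ is pseudoeffective \cite[Theorem 1.1]{B3}.
\item[(F5)] Let $V$ be smooth, and let $M$ be a base point free divisor defining a birational morphism. If $P$ is integral and $P-(2d+1)M$ is big, then $|K_V+P|$ is birational \cite[Lemma 2.3.4]{HMX1}. If $F$ is reduced and $M'=2(2d+1)M$, then $F\cdot M'^{\,d-1}\le2^d\vol(K_V+F+M')$ \cite[Lemma 3.2]{HMX1}.
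\end{enumerate}

\section{Basic constructions}\label{sect:basics}

We now collect three tools. Only the first one involves the Lie bracket.

\subsection{Bounds from Lie brackets}\label{subsect:brackets}

A curve class $\gamma$ on a complex projective manifold $Y$ is \emph{movable} if it is nonnegative on effective divisors. It defines degrees and slopes of torsion free sheaves, and the minimal slope $\mu_{\min}$ is additive under reflexive tensor product, see \cite{GKP} and \cite[Section 2]{CP}.

Let $B$ be a simple normal crossing $\Q$-boundary with $K_Y+B$ pseudoeffective. On an adapted finite cover $p$, the orbifold tangent bundle of $(Y,B)$ is a subsheaf of $p^*T_Y$ with torsion quotient of first Chern class $p^*B$. By \cite[Theorem 1.3]{CP}, all its subsheaves have nonpositive degree on $p^*\gamma$. Intersecting it with $p^*F$ we get
\begin{equation}\label{eq:CP}
c_1(F)\cdot\gamma\le B\cdot\gamma\quad\text{for every subsheaf } F\subset T_Y .
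\end{equation}

\begin{proposition}\label{prop:bracket}
Let $X$ be a $\Q$-factorial klt projective variety of dimension $n$, and let $\sD$ be bracket-generating with $K_\sD$ nef and big. If $K_X+tK_\sD$ is pseudoeffective for an integer $t>0$, then so is
\[
(t+1)\binom{n+1}{2}K_\sD-K_X .
\]
\end{proposition}

\begin{proof}
Choose $B\sim_\Q tK_\sD$ effective with $(X,B)$ klt, and a log resolution $\pi\colon Y\to X$. Let $B_Y$ be the birational transform of $B$ plus the reduced exceptional divisor. Then $K_Y+B_Y$ is pseudoeffective.

Let $\gamma$ be a curve class on $X$ that is nonnegative on effective divisors. We view it as a movable class on $Y$ by setting $\gamma\cdot M=\gamma\cdot\pi_*M$. Put $\ell=K_\sD\cdot\gamma\ge0$. On $Y$ the sheaf $T_\sD$ has degree $-\ell$, and its subsheaves have degree at most $t\ell$ by \eqref{eq:CP}. Thus $\mu_{\min}(T_\sD)\ge-(t+1)\ell$.

Set $T^0=0$ and $T^1=T_\sD$, and let $T^{i+1}$ be the saturation of $T^i+[T^1,T^i]$ in $T_Y$. These sheaves increase strictly until they reach $T_Y$. The bracket induces $\cO_Y$-linear and generically surjective maps
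\[
T^1\otimes T^i/T^{i-1}\longrightarrow T^{i+1}/T^i .
\]
By induction, $\mu_{\min}(T^i/T^{i-1})\ge-i(t+1)\ell$. Adding up the degrees, we obtain
\[
K_X\cdot\gamma\le(t+1)\ell\sum_i i\,\rk(T^i/T^{i-1})\le(t+1)\binom{n+1}{2}\ell .
\]
Since $\gamma$ is arbitrary, the result follows.
\end{proof}

\subsection{Distributions on generic fibres}\label{subsect:fibres}

We will argue by induction on the fibres of Mori fibre spaces. A distribution is in general not tangent to these fibres, so we enlarge the class of objects.

Fix $n$. Let $k\supset\C$ be an algebraically closed field of transcendence degree $e$, and let $X$ be a normal projective $k$-variety of dimension $d=n-e$. In the rest of this section and in Section \ref{sect:small}, a distribution on $X$ is a nonzero saturated subsheaf of $\Der_\C(\cO_X)$. On the smooth locus, the dual of the latter sheaf is an extension
\begin{equation}\label{seq:absolute}
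0\longrightarrow\cO_X^{\oplus e}\longrightarrow\Omega^1_{X/\C}\longrightarrow\Omega^1_{X/k}\longrightarrow0 ,
\end{equation}
so its determinant is $\cO_X(K_X)$. Every such $(X,\sD)$ is the geometric generic fibre of a morphism of complex varieties with a distribution on the total space. Hence the definitions of Section \ref{subsect:sing} and Lemma \ref{lem:discrepancy} carry over.

Let $\Phi=\{1-1/j\mid j\ge1\}\cup\{1\}$. A \emph{weight} is a function $\delta$ from the divisors over $X$ to $\Phi$ such that $\delta\le\eps$ and each model has only finitely many prime divisors of nonzero weight. On a model $Y$ we put
\[
\Delta_Y=\sum_{E\subset Y}\delta(E)E,\qquad L_Y=K_{\sD,Y}+\Delta_Y .
\]
An \emph{effective triple} $(\sD,\delta,S)$ consists of a distribution, a weight and a collection of divisors
\[
S_Y=L_Y+\tfrac1a\operatorname{div}_Y(g),
\]
with $a\ge1$ and $g\in k(X)^*$ independent of $Y$, such that $S_Y\ge0$ on \emph{every} model $Y$. We denote by $s(E)$ the coefficient of $E$ in $S_Y$, for any model $Y$ containing $E$. If $Y$ is $\Q$-factorial and klt, Lemma \ref{lem:discrepancy} and the inequalities $0\le\delta\le\eps$ give
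\begin{equation}\label{eq:upper}
s(E)\le\ord_E(S_Y)+A_Y(E)\quad\text{for every $E$ over $Y$.}
\end{equation}

Let $F$ be the geometric generic fibre of a contraction $Y\to T$. The divisors over $F$ are the extensions, all unramified, of the divisors over $Y$ that dominate $T$. Therefore an effective triple on $Y$ induces one on $F$, with the same $n$ and with $S_F=S_Y|_F$.

\subsection{Logarithmic models}\label{subsect:log}

Let $W$ be a smooth model and let $\Sigma$ be a reduced simple normal crossing divisor on it. By \eqref{eq:log} there is a map
\begin{equation}\label{eq:pfaff}
\Omega^r_{W/\C}(\log\Sigma)\longrightarrow\cO_W(L_\Sigma),
\end{equation}
which is surjective in codimension one. Its image is $\fa\otimes\cO_W(L_\Sigma)$ for an ideal sheaf $\fa$, the logarithmic analogue of the ideal of the singular scheme. For a divisor $E$ on a resolution $Y\to W$, define the integer
\[
c(E):=\ord_E(K_{\sD,Y})+\eps(E)-\ord_E(L_\Sigma).
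\]

\begin{lemma}\label{lem:toroidal}
After a toroidal modification of $(W,\Sigma)$, there is a constant $C$ such that $c(E)\ge-C\,A_{W,\Sigma}(E)$ for every $E$ over $W$. If the data $(W,\Sigma,\cO_W(L_\Sigma),\fa)$ vary in a bounded family, then the modifications and the new data can be taken in a bounded family, and $C$ can be taken uniform.
\end{lemma}

\begin{proof}
Logarithmic forms pull back to forms with at most a logarithmic pole along $E$. Hence $c(E)\ge-\ord_E(\fa)$.

The function $w\mapsto w(\fa)$ on the cone complex of monomial valuations of $(W,\Sigma)$ is piecewise linear, with rational domains of linearity. Choose a regular projective subdivision on whose cones it is linear \cite{KKMS}, and let $\pi\colon(W',\Sigma')\to(W,\Sigma)$ be the corresponding modification. The logarithmic cotangent bundle of $(W',\Sigma')$ is the pullback of that of $(W,\Sigma)$. So, if $Z$ is the divisorial part of $\fa\cO_{W'}$, then
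\[
L_{\Sigma'}=\pi^*L_\Sigma-Z,\qquad \fa\cO_{W'}=\fa'\cdot\cO_{W'}(-Z).
\]
The functions $w(\fa)$ and $w(Z)$ are linear on the new cones and agree on their rays. Thus $w(\fa')=0$ for every monomial valuation $w$. In other words, $\ord_E(\fa')=0$ whenever $A_{W',\Sigma'}(E)=0$. Checking on a log resolution of $\fa'$, we find $C$ such that $(W',\Sigma';\fa'^{\,1/C})$ is log canonical. This gives the inequality.

The construction depends only on $(W,\Sigma,\fa)$. In a family we perform it on a geometric generic fibre, spread it out, and conclude by Noetherian induction.
\end{proof}

\section{Distributions with small canonical divisor}\label{sect:small}

This section shows that a big canonical divisor cannot be very small compared with $-K_X$. We keep the setting of Section \ref{subsect:fibres}.

\begin{proposition}\label{prop:gap}
There is a positive integer $t_n$ with the following property. Let $(\sD,\delta,S)$ be an effective triple on a $\Q$-factorial variety $X$, with $S_X$ big. If $t\ge t_n$ is rational and $(X,tS_X)$ is klt, then $K_X+tS_X$ is pseudoeffective.
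\end{proposition}

Keeping $n$ fixed, we construct by induction integers $1=\tau_0\le\tau_1\le\dots\le\tau_n$ such that $\tau_d$ works when $\dim X\le d$; then $t_n=\tau_n$. There is nothing to prove for $d=0$.

Suppose that $u:=\tau_{d-1}$ exists and $\tau_d$ does not. Then there is a sequence of counterexamples of dimension $d$ with $t\to\infty$, and we may assume $t\ge2u$. We omit the index of the sequence, and \emph{bounded} will mean bounded along it. All the fields $k$ are abstractly isomorphic to $\C$, and we use such isomorphisms when speaking of bounded families of varieties and sheaves.

\subsection{Reduction to Fano varieties}

We use the following observation twice. Let $Y$ be a $\Q$-factorial model with $S_Y$ big, and let $t'\ge u$ be such that $(Y,t'S_Y)$ is klt and $K_Y+t'S_Y$ is not pseudoeffective. By (F1), an MMP for this pair ends in a Mori fibre space. Its base is a point, for otherwise a small $\Q$-factorialization of the geometric generic fibre would contradict the choice of $u$. So the MMP ends in a Fano variety of Picard number one.

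In particular, we may assume that $X$ has Picard number one and that $-(K_X+tS_X)$ is ample. By (F2) we fix a log canonical pair $(X,B)$ with $m(K_X+B)\sim0$, where $m=m(d)$.

\begin{lemma}\label{lem:fano}
There is a model $G$ of $X$, which is a $\Q$-factorial klt Fano variety of Picard number one in a bounded family, with the following properties.
\begin{enumerate}
\item The pair $(X,B)$ is crepant to a pair $(G,B_G)$ with $B_G\ge0$ and $\supp B_G$ of bounded degree. Every prime divisor of $G$ that is exceptional over $X$ lies in $\supp B_G$.
\item The degree of $S_G$ is bounded, and the degree of the birational transform $R_G$ of $S_X$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\eta=1/(u+1)$. Let $\pi\colon Y\to X$, with $Y$ $\Q$-factorial, extract exactly the divisors with $A_X(E)<\eta$. Since $(X,tS_X)$ is klt and $t\ge2u$, we have $u\ord_E(S_X)\le A_X(E)/2$ for every $E$. If $E$ is extracted, then \eqref{eq:upper} yields
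\[
u\,s(E)\le u\ord_E(S_X)+uA_X(E)\le\min\{1-A_{X,uS_X}(E),\ 1-\eta/2\}.
\]
Hence $K_Y+uS_Y\le\pi^*(K_X+uS_X)$. If $E$ is not extracted, it follows that $A_{Y,uS_Y}(E)\ge A_X(E)/2\ge\eta/2$. Thus $(Y,uS_Y)$ is $\eta/2$-lc, and $K_Y+uS_Y$ is not pseudoeffective.

We need $S_Y$ to be big. By \eqref{eq:big} below this holds on every model, and the observation above then produces $G$. It is $\eta/2$-lc, hence bounded by (F3). Since $-(K_G+uS_G)$ is ample, $S_G$ has bounded degree.

In the crepant pullback of $B$ to $Y$, every extracted divisor has coefficient at least $1-\eta>0$. Its pushforward $B_G$ is therefore effective and satisfies $m(K_G+B_G)\sim0$. This proves (1). Likewise, $\pi^*(K_X+tS_X)\ge K_Y+t\pi_*^{-1}S_X$. So $-K_G-tR_G$ is pseudoeffective and $\deg R_G\le\deg(-K_G)/t$.
\end{proof}

In the proof above we used a condition that holds for all the triples occurring in this paper, namely
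\begin{equation}\label{eq:big}
S_Y\text{ is big on every model }Y .
\end{equation}
\emph{The hypothesis that $S_X$ is big in Proposition \ref{prop:gap} is to be understood in this birational sense.} Condition \eqref{eq:big} does not depend on the model. It also passes to geometric generic fibres, because every model of such a fibre is dominated by the geometric generic fibre of a model of the total space. It is thus preserved throughout the induction.

\subsection{A bounded logarithmic model}

Call $(W,\Sigma)$ \emph{admissible} if $p\colon W\to G$ is a resolution and $\Sigma$ is a reduced simple normal crossing divisor containing the exceptional divisors of $p$ and the birational transform of $\supp B_G$. The crepant pullback of $B_G$ is then at most $\Sigma$, so
\begin{equation}\label{eq:A<=1}
A_{W,\Sigma}(P)\le A_{X,B}(P)\le1\quad\text{for every prime divisor }P\subset X .
\end{equation}

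\begin{lemma}\label{lem:bounded}
There are admissible pairs $(W,\Sigma)$, with very ample divisors $H$, such that the data $(W\to G,\Sigma,H,\cO_W(L_\Sigma))$ are bounded and:
\begin{enumerate}
\item $\supp\Delta_W\subset\Sigma$, and $S_W$ has bounded degree;
\item $c(P)$ is bounded from below as $P$ ranges over the prime divisors of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fano} there is a bounded choice of admissible pairs; we first make two remarks valid for any such choice. Let $F$ be the reduced exceptional divisor of $p$. By \eqref{eq:upper},
\[
S_W\le p^*(S_G-K_G)+K_W+F .
\]
Since $G$ has Picard number one, the right hand side has bounded degree, hence so does $S_W$.

Next, by the logarithmic version of \eqref{seq:absolute}, the sheaf $\Omega^1_{W/\C}(\log\Sigma)$ has bounded Castelnuovo--Mumford regularity. So $\Omega^r_{W/\C}(\log\Sigma)(bH)$ is globally generated for a bounded $b$. By \eqref{eq:pfaff}, the sheaf $\fa(L_\Sigma+bH)$ is globally generated as well. In particular, the degrees of $L_\Sigma$ and $K_{\sD,W}$ are bounded from below.

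It follows that $\Delta_W\sim_\Q S_W-K_{\sD,W}$ has bounded degree. Its nonzero coefficients are at least $1/2$, so its support has bounded degree too. Adding this support to $\Sigma$ and resolving again, we achieve (1).

Now $\deg L_\Sigma\le\deg S_W+\deg\Sigma$. Thus $L_\Sigma+bH$ is linearly equivalent to an effective divisor of bounded degree, and $\fa$ is the base ideal of a subsystem of $|L_\Sigma+bH|$. Therefore $(W,\Sigma,\cO_W(L_\Sigma),\fa)$ is bounded. The modification of Lemma \ref{lem:toroidal} preserves admissibility and (1), and it gives (2) by \eqref{eq:A<=1}.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $E_1,\dots,E_q$ be the components of $\Sigma$, and consider the effective divisor
\[
S_W+\sum_i\bigl(\eps(E_i)-\delta(E_i)\bigr)E_i=\sum_i\alpha_iE_i+R ,
\]
where $R$ has no component in $\Sigma$. It equals $L_\Sigma+\frac1a\operatorname{div}_W(g)$, and the $\alpha_i$ are bounded. By Lemma \ref{lem:fano} we have $R\le p^*R_G$, so $\deg R\to0$. Passing to a subsequence, we may assume that $q$ is constant, that $\alpha_i\to\beta_i\ge0$, and that all intersection numbers among $H,L_\Sigma,E_1,\dots,E_q$ are constant.

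We claim that the $\mathbb R$-divisor
\[
Q:=R+\sum_i(\alpha_i-\beta_i)E_i\ \equiv\ L_\Sigma-\sum_i\beta_iE_i
\]
is numerically trivial. Its degree is constant and tends to $0$, which settles the case $d=1$. Suppose $d\ge2$, and let $M$ be one of $H,L_\Sigma,E_i$. There is a bounded $b$ such that $bH\pm M$ are ample, so $|R\cdot M\cdot H^{d-2}|\le b\deg R\to0$. Hence the constant $Q\cdot M\cdot H^{d-2}$ vanishes. It follows that $Q\cdot H^{d-1}=Q^2\cdot H^{d-2}=0$, and the Hodge index theorem proves the claim.

Let $P$ be a prime divisor of $X$. By the definition of $c$,
\begin{equation}\label{eq:s}
s(P)=\sum_i\alpha_i\ord_P(E_i)+\ord_P(R)+c(P)-\bigl(\eps(P)-\delta(P)\bigr).
\end{equation}
Define
\[
x(P)=\sum_i\beta_i\ord_P(E_i)+c(P),\qquad s_\infty(P)=x(P)-\bigl(\eps(P)-\delta(P)\bigr),
\]
so that $s(P)-s_\infty(P)=\ord_P(Q)$. Pulling $Q$ back to a common resolution and pushing it forward to $X$, we obtain
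\begin{equation}\label{eq:limit}
S_X\equiv\sum_{P\subset X}s_\infty(P)\,P .
\end{equation}

Since $(X,tS_X)$ is klt, $s(P)<1/t$. In \eqref{eq:s}, the terms $\alpha_i\ord_P(E_i)$ and $\ord_P(R)$ are nonnegative, and $c(P)$ is bounded from below. Hence the integer $c(P)$ is bounded, and so is the integer $\ord_P(E_i)$ for each $i$ with $\beta_i>0$. These bounds are uniform in $P$, and they have two consequences. First, $x(P)$ lies in a fixed finite set $\Lambda$. Second,
\[
s_\infty(P)\le\frac1t+\sum_{\beta_i>0}|\beta_i-\alpha_i|\ord_P(E_i),
\]
and the right hand side tends to $0$ uniformly in $P$.

On the other hand, $\eps(P)-\delta(P)$ is either $0$ or the inverse of a positive integer. The positive numbers of the form $x$ or $x-1/j$, with $x\in\Lambda$ and $j\ge1$, are bounded away from $0$. Therefore, far enough in the sequence, $s_\infty(P)\le0$ for every $P$. By \eqref{eq:limit}, this contradicts the bigness of $S_X$.
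\end{proof}

\section{Distributions with \texorpdfstring{$K_\sD$}{K} nef and big}\label{sect:nef}

From now on we work over $\C$ again. We fix the integers
\[
t=t_n+1,\qquad C=t\binom{n+1}{2}.
\]

\subsection{Adjoint linear systems}

We allow a boundary in the next statement, since it will be needed for quotients in Section \ref{sect:aut}.

\begin{proposition}\label{prop:adjoint}
There is a positive integer $l=l(n)$ with the following property. Let $(X,\Delta)$ be a $\Q$-factorial klt projective pair of dimension $n$ with coefficients in $\Phi$. Let $\sD$ be a distribution such that $(\sD,\Delta)$ is log canonical and $L=K_\sD+\Delta$ is nef and big. Then $K_X+t_nL$ is pseudoeffective, and $|l(K_X+\lceil tL\rceil)|$ defines a birational map.
\end{proposition}

\begin{proof}
Let $\delta(E)$ be the coefficient of $E$ in $\Delta$ if $E\subset X$, and let $\delta(E)=\eps(E)$ if $E$ is exceptional over $X$. This is a weight, because $(\sD,\Delta)$ is log canonical.

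As $L$ is nef and big, there is an effective divisor $S_X=L+\frac1a\operatorname{div}(g)$ with $(X,\Delta+tS_X)$ klt. Define $S_Y$ by the same formula on every model. For exceptional $E$ we have $s(E)=\ord_E(S_X)+A_{\sD,\Delta}(E)$. Thus $S_Y\ge\pi^*S_X$ for every birational morphism $\pi\colon Y\to X$, and $(\sD,\delta,S)$ is an effective triple satisfying \eqref{eq:big}. The first assertion now follows from Proposition \ref{prop:gap}.

On a model $Y$ put
\[
\Theta_Y=\lceil t\Delta_Y\rceil-t\Delta_Y,\quad B_Y=\Theta_Y+tS_Y,\quad J_Y=K_Y+\lceil tL_Y\rceil\sim_\Q K_Y+B_Y .
\]
The coefficient $\theta(E)$ of $E$ in $\Theta_Y$ vanishes if $E$ is exceptional over $X$, and it is the fractional part of $t/j$ if $\delta(E)=1-1/j$. Hence $\Theta_X\le\Delta$ and $\theta(E)\le t/(t+1)$. In particular, $(X,B_X)$ is klt. For a $\Q$-factorial model $Y$, the discrepancy of $J_Y$ along $E$ is
\[
\lambda_Y(E):=A_{Y,B_Y}(E)-1+\theta(E)+t\,s(E),
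\]
and it vanishes when $E\subset Y$.

A divisor with $\lambda_X(E)<0$ has $A_{X,B_X}(E)<1$. By (F1) there is a $\Q$-factorial model $\pi\colon Y\to X$ extracting exactly these divisors. Then $K_Y+B_Y\le\pi^*(K_X+B_X)$, so $(Y,B_Y)$ is klt and $\lambda_Y(E)\ge0$ for every $E$. By Proposition \ref{prop:gap}, $K_Y+t_nS_Y$ is pseudoeffective, hence $J_Y$ is big.

Let $Z$ be a minimal model of $(Y,B_Y)$. Log discrepancies do not decrease along the MMP, so $\lambda_Z\ge0$. By \eqref{eq:upper}, for every $E$ we have
\[
0\le\lambda_Z(E)\le A_Z(E)-1+\theta(E)+tA_Z(E)\le(t+1)A_Z(E)-\frac1{t+1}.
\]
Therefore $Z$ is $(t+1)^{-2}$-lc. The divisor $J_Z$ is integral, nef and big, and $J_Z-K_Z\sim_\Q B_Z\ge0$. By (F4), $|lJ_Z|$ is birational for some $l$ depending only on $n$. Finally, $H^0(lJ_Z)=H^0(lJ_Y)\subset H^0(lJ_X)$.
\end{proof}

\subsection{Pluricanonical maps}

Let $(X,\sD)$ be as in the Main Theorem. We apply Proposition \ref{prop:adjoint}, with $\Delta=0$, and then Proposition \ref{prop:bracket} on a small $\Q$-factorialization of $X$. This gives the comparison announced in the Introduction:
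\begin{equation}\label{eq:comparison}
t_nK_\sD+K_X\quad\text{and}\quad CK_\sD-K_X\quad\text{are pseudoeffective.}
\end{equation}
It also shows that $|l(K_X+tK_\sD)|$ is birational.

\begin{proof}[Proof of item (1) of the Main Theorem]
Let $\pi\colon V\to X$ be a resolution on which the moving part $M$ of $|l(K_X+tK_\sD)|$ is base point free. By \eqref{eq:comparison}, the divisor $l(C+t)\pi^*K_\sD-M$ is pseudoeffective. Set
\[
m_n=C+(2n+1)\,l\,(C+t)+1 .
\]
For $m\ge m_n$, let $P=\lceil\pi^*(mK_\sD-K_X)\rceil$. Using \eqref{eq:comparison} again, we see that $P-(2n+1)M$ is big. By (F5), $|K_V+P|$ is birational. Since $\pi_*(K_V+P)=mK_\sD$, so is $|mK_\sD|$. The volume of a divisor defining a birational map is at least $1$, whence $K_\sD^n\ge m_n^{-n}$.
\end{proof}

\section{Distributions with bounded volume}\label{sect:volume}

Item (1) already bounds the degree of a birational image of $X$. What remains is to bound the degree of the distribution induced on it.

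\begin{proof}[Proof of item (2) of the Main Theorem]
Write $m=m_n$. Let $\pi\colon V\to X$ be a resolution on which the moving part $M$ of $|mK_\sD|$ is base point free, and let $F$ be its reduced exceptional divisor. Both $M$ and $m\pi^*K_\sD$ are nef, and their difference $m\pi^*K_\sD-M$ is pseudoeffective. So
\[
M^n\le m^nv,\qquad \pi^*K_\sD\cdot M^{n-1}\le m^{n-1}v .
\]
By Lemma \ref{lem:discrepancy},
\[
K_{\sD,V}\le\pi^*(K_\sD-K_X)+K_V+F .
\]
We bound the intersection of each term with $M^{n-1}$. For the first one, \eqref{eq:comparison} gives the bound $tm^{n-1}v$. For the second, the intersection of $n-1$ general members of $|M|$ is a smooth curve mapping birationally onto a curve of degree $M^n$. Its genus is therefore bounded, and $K_V\cdot M^{n-1}\le(M^n)^2$ by adjunction. For the third, put $h=2(2n+1)$. Then (F5) and \eqref{eq:comparison} give
\[
F\cdot M^{n-1}\le2^n\vol(K_V+F+hM)\le2^n\vol(K_X+hmK_\sD)\le2^n(C+hm)^nv .
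\]

Let $X'$ be the normalization of the image of $V$ under $|M|$, polarized by the pullback of the hyperplane class. The image has bounded degree, so the polarized varieties $X'$ and their tangent sheaves form a bounded family. We have just shown that $\deg K_{\sD,X'}$ is bounded from above. Hence the torsion free quotient $T_{X'}/T_\sD$ has degree bounded from above. By Grothendieck's lemma \cite[Lemme 2.5]{Gr}, such quotients form a bounded family. The pairs $(X',\sD)$ are thus parametrized by finitely many Quot schemes of finite type.
\end{proof}

The bracket-generating hypothesis cannot be removed. The following construction goes back to Xiao, and it was used for this purpose by Passantino \cite[Section 4]{Pa}.

\begin{example}\label{ex:xiao}
Let $\Gamma$ be a hyperelliptic curve with a Weierstrass point $w$. Let $X$ be the double cover of $\Gamma\times\p1$ associated with $\cO(w)\boxtimes\cO(3)$, branched along a general member of $|\cO(2w)\boxtimes\cO(6)|$. The surface $X$ is smooth and the fibres of $X\to\Gamma$ are nodal. So the foliation $\sD$ defined by these fibres is log canonical, and $K_\sD=K_{X/\Gamma}$ is the pullback of $\cO(w)\boxtimes\cO(1)$. Thus $K_\sD$ is ample with $K_\sD^2=4$. However, the irregularity of $X$ is at least the genus of $\Gamma$, which is arbitrary.
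\end{example}

\section{Distributions with many automorphisms}\label{sect:aut}

As in \cite{HMX1}, we bound the order of a group by bounding a volume on the quotient from below.

\begin{proof}[Proof of item (3) of the Main Theorem]
Let $G$ be a finite group of automorphisms of $(X,\sD)$, and let $f\colon X\to X'=X/G$. The distribution descends to a distribution $\sD'$ on $X'$. For a prime divisor $E\subset X'$, let $j_E$ be the ramification index of $f$ over $E$, and put
\[
\Gamma=\sum_E\Bigl(1-\frac1{j_E}\Bigr)E,\qquad \Delta=\sum_E\eps(E)\Bigl(1-\frac1{j_E}\Bigr)E,\qquad L=K_{\sD'}+\Delta .
\]
By \eqref{eq:cover} we have $K_X\sim f^*(K_{X'}+\Gamma)$ and $K_\sD\sim f^*L$. The same formulas on higher models show that $A_X$ and $A_\sD$ are obtained from $A_{X',\Gamma}$ and $A_{\sD',\Delta}$ by multiplying by ramification indices. So $(X',\Gamma)$ is klt, $(\sD',\Delta)$ is log canonical, and $L$ is nef and big.

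Since $\Delta\le\Gamma$, Proposition \ref{prop:adjoint} applies on a small $\Q$-factorialization of $X'$. Moreover, $K_{X'}+\lceil tL\rceil\le K_{X'}+\Gamma+tL$, so the latter divisor has volume at least $l^{-n}$. Pulling back to $X$ and using \eqref{eq:comparison}, we conclude that
\[
|G|\,l^{-n}\le\vol(K_X+tK_\sD)\le(C+t)^nK_\sD^n .
\]
We may therefore take $c_n=l^n(C+t)^n$.
\end{proof}

\begin{example}
Linear growth in the volume does occur. Let $X$ be an abelian threefold and let $\sD$ be given by a general section of $\Omega^1_X\otimes N$, with $N$ sufficiently ample. By Example \ref{ex:general}, $\sD$ is non-integrable and minimal of general type, with $K_\sD=N$. Its pullback under multiplication by $j$ has volume $j^6N^3$, and it is preserved by the $j^6$ translations by $j$-torsion points.
\end{example}

\end{document}
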